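\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{pr}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{co}{Corollary}
\newtheorem{prob}{Problem}
\def\Proof{\noindent{\sl Proof.}\ }
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\A{\mathbb A}
\def\HH{\mathbb H}
\def\F{\mathcal F}
\def\N{\mathcal N}
\def\Aut{\mathop{\rm Aut}}
\def\Spin{{\rm Spin}}
\def\Hom{{\rm Hom}}

\title{Stably wild automorphisms of polynomial and free Poisson algebras over the complex numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an involution of a polynomial algebra over $\Q$ which is not stably tame over any field of characteristic zero, in particular over $\C$. For all large $n$ the group $\Aut\C[x_1,\ldots,x_n]$ maps onto an uncountable abelian group of exponent two. The same results hold for free Poisson algebras and for symplectic Poisson algebras.
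\end{abstract}

\noindent {\bf Mathematics Subject Classification (2020):} Primary 14R10, 17B63; Secondary 14C30, 19J10.

\noindent {\bf Key words:} automorphisms, stable tameness, Poisson algebras, Whitehead torsion.

\section{Introduction}

In two variables, polynomial algebras have only tame automorphisms \cite{Jung,Kulk}. Makar-Limanov, Turusbekova and Umirbaev \cite{MTU} extended this to free Poisson algebras in characteristic zero. In three variables the Nagata automorphism is wild, by Shestakov and Umirbaev \cite{SU} in characteristic zero and by Kuroda \cite{Kuroda} in characteristic $p\geq7$. Another wild automorphism of the free Poisson algebra in three variables was found in \cite{SZ}. The tame generators problem in four or more variables is recorded as open in \cite{Kuroda}.

An automorphism is called {\em stably tame} if it becomes tame after adjoining finitely many variables on which it acts identically. Otherwise it is {\em stably wild}. The Nagata automorphism is stably tame \cite{Smith}, and so is the example of \cite{SZ}. Berson, van den Essen and Wright \cite{BEW} proved that all automorphisms in two variables over a regular ring are stably tame. The stable tameness problem asks whether every polynomial automorphism is stably tame. A weaker question, going back to the $K$-theory of Connell \cite{Connell}, is whether the Jacobian determinant is the only abelian invariant of the stable automorphism group.

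We answer both questions in the negative over $\C$. We construct an involution $\varphi$ over $\Q$ which, after any stabilization, is not a product of squares of complex automorphisms. Linear automorphisms over $\C$ and exponentials of locally nilpotent derivations are squares. So $\varphi$ is stably wild over every field of characteristic zero. A family of such involutions shows that the stable group has an uncountable quotient of exponent two. The number of variables is very large, and we do not estimate it.

The involution comes from a simplicial complex, by a construction that turns collapses into stable isomorphisms of varieties. The obstruction is a character of $\Aut\A^n$. It compares two real embeddings of the endomorphism field of a Jacobian on the cohomology of compactifications of $\A^n$. Its model is the $K_2$-invariant of pseudo-isotopies of Hatcher and Wagoner \cite{HW}, and it is built from weight complexes \cite{Deligne,GS,Bondarko}. Whitehead torsion in algebraic geometry was discussed in \cite{AM,Payne}, and the analogy between affine modifications and handles in \cite{ADWW}. Signs of real determinants were applied to Whitehead torsions of dihedral groups by Rothaus \cite{Rothaus}. Abelian quotients of Cremona groups were found in \cite{BLZ,LS} by different methods.

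In Sections 2 and 3 we construct the involutions. In Sections 4 and 5 we define the character, and in Section 6 we evaluate it. Section 7 contains the main theorems.

\section{Varieties attached to simplicial complexes}

Let a finite group $\Gamma$ act on a finite set $\Omega$. The diagonal action on $\Lambda=2^\Omega\times\Gamma$ is free. For $\lambda=(\rho,\gamma)$ put $|\lambda|=\rho$. Let $E$ be the affine space over $\Q$ with coordinates indexed by $\Lambda$ and with the usual dot product. Given an invariant set $\N\subset\Lambda$, take vector variables $u_j\in E$ for $j\in\Omega$ and $v_{\lambda,j}\in E$ for $\lambda\in\N$, $j\in|\lambda|$. Put $s=\sum_ju_j$ and $y_{\lambda,j}=v_{\lambda,j}\cdot u_j$. Define the $\Gamma$-variety $X(\N)$ by
\begin{equation}\label{eq}
s_\lambda+\sum_{j\in|\lambda|}y_{\lambda,j}=1,\qquad\lambda\in\N.
\end{equation}
For a nonempty invariant family $\F$ of nonempty subsets of $\Omega$ put $X(\F)=X(\F\times\Gamma)$.

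At a point of $X(\F)$ let $I=\{j:u_j=0\}$. Then $I\neq\Omega$, and the differentials of the equations and of the coordinates of the $u_j$, $j\in I$, are linearly independent. Indeed, an equation with $|\lambda|\not\subset I$ can be solved for one of its own variables $v$. Modulo the $du_j$, $j\in I$, the remaining equations have differentials $\sum_{l\notin I}d(u_l)_\lambda$. In particular $X(\F)$ is smooth.

Write $X\sim X'$ if the two varieties become equivariantly isomorphic after multiplication by linear representations of $\Gamma$.

\begin{lm}\label{move}
Let $\sigma\subset\Omega$ and $i\in\Omega$, and suppose that $\sigma$ does not meet $O=\Gamma i$. Suppose that for every $\rho\in\F$ containing $i$ we have $\rho\cap O=\{i\}$, and $\sigma\cup(\rho\setminus i)$ contains a member of $\F$. Then $X(\F\cup\Gamma\sigma)\sim X(\F)$.
\end{lm}
\Proof It suffices to add one orbit $\Gamma\mu$ with $|\mu|=\sigma$ to an invariant set $\N$ whose supports satisfy the hypothesis. Let $P$ be the product of $X(\N)$ and the representation with coordinates $v_{\gamma\mu,j}$ and $t_\gamma$, where $\gamma\in\Gamma$ and $j\in\gamma\sigma$. Put
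$$F_\gamma=s_{\gamma\mu}+\sum_{j\in\gamma\sigma}y_{\gamma\mu,j}-1.$$
The equations $F_\gamma=0$ define the product of $X(\N\cup\Gamma\mu)$ and a representation. The equations $F_\gamma+t_\gamma=0$ define the product of $X(\N)$ and a representation. So we need an equivariant automorphism of $P$ taking every $F_\gamma$ to $F_\gamma+t_\gamma$.

Let $B$ be the algebra generated by the $y_{\lambda,j}$ with $\lambda\in\N$ and $|\lambda|\cap O=\emptyset$. For each $\lambda\in\N$ with $i\in|\lambda|$ choose $\lambda'\in\N$ with $|\lambda'|\subset\sigma\cup(|\lambda|\setminus i)$. Then $|\lambda'|\cap O=\emptyset$ and $s_{\lambda'}\in B$. Multiplying the equations (\ref{eq}) for these $\lambda'$ gives
$$1=a+b+p,\qquad a=\sum a_{\lambda'}s_{\lambda'},\quad b=\sum_{j\in\sigma}b_j\cdot u_j,\quad
p=\prod_\lambda\sum_{j\in|\lambda'|\setminus\sigma}y_{\lambda',j},$$
with $a_{\lambda'},b,p\in B$. For each such $\lambda$ we can write $p=\sum_{j\in|\lambda|\setminus i}p_{\lambda,j}\cdot u_j$. The vectors $p_{\lambda,j}$ involve only the variables that occur in the generators of $B$. Consider three equivariant automorphisms of $P$.

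1) Let $\Theta=1+\sum_{\gamma,\lambda'}t_\gamma\gamma(a_{\lambda'})e_{\gamma\mu,\gamma\lambda'}$, where the $e$'s are matrix units. Then $(\Theta-1)^2=0$. Apply $\Theta$ to all vectors $u$ and its inverse transpose to all vectors $v$. This fixes all $y$'s, and hence $\Theta$. It fixes $s_\lambda$ for $\lambda\in\N$ and adds $t_\gamma\gamma(a)$ to $F_\gamma$.

2) Add $t_\gamma\gamma(b_j)$ to $v_{\gamma\mu,\gamma j}$. This adds $t_\gamma\gamma(b)$ to $F_\gamma$.

3) Add $t_\gamma\gamma(p)$ to the coordinate $\gamma\mu$ of $u_{\gamma i}$. For $\lambda\in\N$, $i\in|\lambda|$ and $j\in|\lambda|\setminus i$, subtract $t_\gamma(v_{\gamma\lambda,\gamma i})_{\gamma\mu}\gamma(p_{\lambda,j})$ from $v_{\gamma\lambda,\gamma j}$. The increments do not involve any variable that is moved, and (\ref{eq}) is preserved. This automorphism adds $t_\gamma\gamma(p)$ to $F_\gamma$.

All three fix $B$ and the $t_\gamma$, so their product is the required automorphism. $\Box$

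\medskip

Now let $\Omega_0$ be the union of a fixed point $*$ and a nonempty free $\Gamma$-set. Call an invariant simplicial complex $\Sigma$ with vertices in $\Omega_0$ {\em admissible} if no face contains two vertices of one orbit. Form $\Omega$ by adding three points $\alpha_x,\beta_x,\delta_x$ to $\Omega_0$ for each $x\neq*$. Let $\F(\Sigma)$ consist of the subsets of $\Omega_0$ that are not faces of $\Sigma$, together with the pairs
$$\{x,\alpha_x\},\quad\{\alpha_x,\beta_x\},\quad\{\beta_x,\delta_x\},\quad\{\delta_x,x'\}\quad(x'\in\Gamma x\setminus x).$$
These pairs are a variant of the edge subdivision in \cite{Csorba}. Put $X_\Sigma=X(\F(\Sigma))$.

\begin{lm}\label{collapse}
Let $\sigma$ be a face of an admissible complex $\Sigma$ containing a vertex $a\neq*$. Suppose that its only proper coface is $\sigma\cup i$, where $i\neq*$. Let $\Sigma'$ be obtained by removing the orbits of these two faces. Then $X_\Sigma\sim X_{\Sigma'}$. If $\Sigma$ is a cone with apex $*$, then $X_\Sigma$ is equivalent to a point.
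\end{lm}
\Proof We apply Lemma \ref{move} repeatedly, calling its point $i$ the pivot. Each step adds or deletes a whole orbit. With a pivot $\beta_x$ we may add or delete any set that has no points $\beta$ and properly contains a member of the family.

Put $O=\Gamma i$. First delete all subsets of $\Omega_0$ that contain two points $x,x'$ of $O$. The pivot is $\beta_x$, and the hypothesis holds because of the pairs $\{x,\alpha_x\}$ and $\{\delta_x,x'\}$. The sets $\sigma\cup x$ for $x\in O\setminus i$, and $\{a,\gamma a\}$ for $\gamma\neq1$, remain in the family.

Next add $\sigma\cup\alpha_i$ with pivot $\delta_i$. The members containing the pivot are $\{\beta_i,\delta_i\}$ and the $\{\delta_i,x\}$, so the hypothesis holds. For $x\in O\setminus i$ add $\sigma\cup\delta_x$ with pivot $\alpha_x$. The members containing this pivot are $\{x,\alpha_x\}$, $\{\alpha_x,\beta_x\}$ and $\gamma\sigma\cup\alpha_x$, where $\gamma i=x$. For the last one we use $\{a,\gamma a\}\subset\sigma\cup\gamma\sigma$.

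Now add $\sigma$ with pivot $i$. The pairs $\{i,\alpha_i\}$ and $\{i,\delta_x\}$ are covered by the preceding step. If $\rho\subset\Omega_0$ is a member containing $i$, then $\sigma\cup(\rho\setminus i)$ misses $O$. It is not a face, since otherwise it would equal $\sigma$, and $\rho$ would be a face. So it is a member.

Finally delete $\sigma\cup\alpha_i$ and the $\sigma\cup\delta_x$, add $\sigma\cup i$, and restore the sets deleted at the start. The result is $\F(\Sigma')$.

If $\Sigma$ is a cone, then every member containing $*$ properly contains a member without $*$, and can be deleted. After that, (\ref{eq}) can be solved for coordinates of $u_*$. $\Box$

\medskip

From now on $\Gamma$ is the dihedral group of order $14$, generated by reflections $r_1,r_2$, and $g=r_1r_2$. The element $w=1+r_1-r_2$ is a unit of $\Z[\Gamma]$, since
$$w(1-r_1+r_2)=g+g^{-1}-1,\qquad(g+g^{-1}-1)(1+g+g^{-1}-g^3-g^{-3})=1.$$

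We use the following classical facts \cite{W39,W50,Milnor,Cohen}. Let $L$ be a finite connected simplicial complex. Every element of the Whitehead group of $\pi_1L$ is the torsion of a finite simplicial complex that deformation retracts to $L$. Torsions add under union along $L$. If the torsion is zero, then the complex can be transformed into $L$ by elementary simplicial expansions and collapses relative to $L$.

Choose $L$ with $\pi_1L=\Gamma$, and complexes $\Sigma_1,\Sigma_2$ with torsions $w$ and $w^{-2}$. After subdivision, $L$ is a full subcomplex of both. Glue two copies of $\Sigma_1$ and one copy of $\Sigma_2$ along $L$. Pass to the universal cover and attach a cone with apex $*$ over $\widetilde L$. Call the result $\Sigma$.

The glued complex has zero torsion. Lifting its deformation to $L$, we connect $\Sigma$ with the cone over $\widetilde L$ by moves as in Lemma \ref{collapse} and their inverses. Let $\Omega_0$ consist of all the vertices that occur. The exchange of the two copies of $\Sigma_1$ commutes with $\Gamma$. Extend it by the identity to the rest of $\Omega_0$, and let it act on $\Lambda$ through the first factor. Thus $G=\Gamma\times\Z/2$ acts on $X_\Sigma$ by permutations of coordinates. Lemma \ref{collapse} gives the following statement.

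\begin{pr}\label{trivial}
As a $\Gamma$-variety, $X_\Sigma$ is equivalent to a point.
\end{pr}

\section{A family of involutions}

The curves below are due to Mestre \cite{Mestre}. Take an elliptic curve over $\Q$ with a rational point of order $7$. The translation by this point and the map $-1$ generate an action of $\Gamma$. The quotient map $\xi$ to $\mathbb P^1$ is branched over $\infty$ and three points $e_1,e_2,e_3$. For $\kappa\in\C\setminus\{e_1,e_2,e_3\}$ let $\overline Y_\kappa$ be the smooth projective double cover $z^2=\xi-\kappa$ of the elliptic curve. It is a $\Gamma$-cover of the $z$-line, defined over $\Q(\kappa)$. It restricts to an \'etale cover $Y_\kappa\to S$, where
$$S=\{q(z)\neq0\}\subset\A^1,\qquad q(z)=\prod_j(z^2+\kappa-e_j).$$

The quotient $C_\kappa$ of $\overline Y_\kappa$ by $-1$ is given by $z^2=\xi(x)-\kappa$. Here $\xi(x)$ is a rational function of degree $7$ with one simple pole and three double poles. So $C_\kappa$ has genus $3$. Put $H_\kappa=H^1(C_\kappa,\Q)$. Since $\overline Y_\kappa/\Gamma$ is rational, $g+g^{-1}$ generates an action of the cubic field $F=\Q(\cos\frac{2\pi}7)$ on $H_\kappa$. The curve $\overline Y_\kappa/\langle g\rangle$ has genus $2$, and $H^1(\overline Y_\kappa,\Q)$ is the sum of its first cohomology and two copies of $H_\kappa$. Call $\kappa$ {\em good} if the endomorphism algebra of the Hodge structure $H_\kappa$ is $F$. In that case $H_\kappa$ is simple.

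\begin{lm}\label{good}
There is a good rational $\kappa$. There are continuum many good $\kappa$ with pairwise nonisomorphic $H_\kappa$.
\end{lm}
\Proof Join $\kappa$ to the $e_j$ by disjoint arcs. The three monodromies of $\xi$ are reflections generating $\Gamma$, so we may assume that the first two are distinct. Then the preimages of the first two arcs join the seven roots of $\xi(x)=\kappa$ into a path with six edges. The corresponding vanishing cycles on $C_\kappa$ form a chain of type $A_6$, and hence a basis of $H_\kappa$.

By the Picard--Lefschetz formula, the monodromies at $e_1,e_2$ are $1+N_1$ and $1+N_2$, with $N_j^2=0$. The images $L_1,L_2$ of $N_1,N_2$ are spanned by alternate cycles of the chain, and $N_2L_1=L_2$. The eigenvalues of $N_1N_2$ on $L_1$ are the three distinct numbers $-4\cos^2(\pi j/7)$, $1\leq j\leq3$. So the commutant of $N_1,N_2$ has dimension at most $3$.

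Endomorphisms of the geometric generic Jacobian commute with powers of the monodromies, and hence with $N_1,N_2$. Therefore every transcendental $\kappa$ is good. By Masser's theorem \cite{Masser}, an abelian scheme over a dense open subset of $\A^1_\Q$ has rational fibres with the same geometric endomorphism algebra as the generic fibre. This gives the first assertion. The monodromy is infinite, so the family is not isotrivial. Hence each isogeny class occurs for only countably many $\kappa$. $\Box$

\medskip

For a $G$-variety $W$ put $W^\kappa=(W\times Y_\kappa)/\Gamma$. This is a variety with an involution over $S$. Let $Z=X_\Sigma^\kappa$. Write $S$ as the curve $f=0$ in the plane with coordinate ring $R=\Q(\kappa)[z,t]$, where $f=tq(z)-1$.

Vector bundles on $S$ are trivial. Apply this to the eigenbundles of the twists of the ambient space of $X_\Sigma$ and of the space of equations (\ref{eq}). We find that $Z$ is defined in $S\times\A^n$ by polynomials $F_1,\ldots,F_r$ whose differentials along $\A^n$ are independent on $Z$. The involution changes the signs of some of the coordinates $x_1,\ldots,x_n$, and the $F_l$ are eigenvectors. Lift them to eigenvectors in $R[x]$ and put
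$$\mathcal X_\kappa=\{F_l=fw_l,\ 1\leq l\leq r\}\subset\A^2\times\A^n\times\A^r.$$
Let the involution act on $w_l$ by the same sign as on $F_l$. This variety is smooth over $\A^2$. It is $Z\times\A^r$ over $S$, and a trivial vector bundle over the complement of $S$.

\begin{pr}\label{affine}
There are integers $c$ and $N$, independent of $\kappa$, such that $\mathcal X_\kappa\times\A^c\cong\A^N$ over $\Q(\kappa)$.
\end{pr}
\Proof We use an argument of Asanuma \cite{Asanuma}. By flatness, the coordinate ring of $\mathcal X_\kappa$ is $R[x][I/f]$, where $I$ is the ideal of $Z$ in $R[x]$. Proposition \ref{trivial} gives $Z\times\A^a\cong S\times\A^b$ over $S$, with $a,b$ independent of $\kappa$. Adding $a$ variables to $x$ multiplies $\mathcal X_\kappa$ by $\A^a$, so assume that $Z\cong S\times\A^b$. Let this isomorphism and its inverse be given by tuples $y(x)$ and $h(y)$ of polynomials over $R$.

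Adjoin $b$ new variables $x'$ to the ring and to the ideal. This multiplies $\mathcal X_\kappa$ by $\A^b$. The elements $\tilde y=x'+y(x)$ and $\tilde x=x-h(\tilde y)$ are coordinates over $R$, and $I+(x')=(f,\tilde x)$. So the resulting ring is the polynomial ring $R[\tilde y,\tilde x/f]$. $\Box$

\medskip

Let $\varphi_\kappa$ be the involution of $\A^N$ obtained in this way, acting identically on the factor $\A^c$.

\section{Weight complexes}

In Sections 4--6 all varieties are complex. Regard $\overline\Q$ as a subfield of $\C$. Choose an automorphism $\tau$ of $\overline\Q$ which is trivial on every Galois extension of $\Q$ of degree a power of $2$, and which takes $2\cos\frac{2\pi}7$ to $2\cos\frac{4\pi}7$. This is possible because $F$ has degree $3$. Put
$$K=\{a\in\overline\Q:\ a\in\R,\ \tau a\in\R\},$$
with the two real embeddings $\nu_1={\rm id}$ and $\nu_2=\tau$.

An element of $K^*$ is a square if and only if it is positive under both embeddings. Positive rational numbers are fourth powers. The number $\varepsilon=2\cos\frac{2\pi}7-1$ is positive under $\nu_1$ and negative under $\nu_2$. So the square classes of $K$ are $\pm1$ and $\pm\varepsilon$. Since $\langle1,-1\rangle\cong\langle\varepsilon,-\varepsilon\rangle$, a nondegenerate quadratic form over $K$ is determined by its dimension and its two signatures. Note also that
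\begin{equation}\label{fourth}
\varepsilon^2\notin\Q^*K^{*4}.
\end{equation}

Fix a good $\kappa$, put $H=H_\kappa$, and choose a polarization $\psi$ of $H$. Embed $F$ in $K$ by $g+g^{-1}\mapsto2\cos\frac{2\pi}7$. On graded polarizable rational mixed Hodge structures define the exact functor
$$V=\bigoplus_rV_r,\qquad V_r(\mathcal H)=\Hom(H(-r),{\rm gr}^W_{2r+1}\mathcal H)\otimes_FK.$$
It ignores Tate twists and vanishes on structures of Tate type. Write $V(U)=V(H^*(U,\Q))$. If $U$ is smooth and projective, then the formula
$$\int_U\alpha(x)\cup\beta(y)=\psi(\langle\alpha,\beta\rangle x,y),\qquad x,y\in H,$$
defines a nondegenerate form $\langle\,,\rangle$ on $V(U)$. It is symmetric because both $\psi$ and the cup product of odd classes are skew.

Let $U$ be smooth and quasi-projective. By a compactification we mean a smooth projective $\overline U\supset U$ whose boundary is a simple normal crossings divisor with components $D_i$. Any two compactifications are dominated by a third. Put $D_I=\bigcap_{i\in I}D_i$ and
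$$A=A(\overline U)=\bigoplus_qA^q,\qquad A^q=\bigoplus_{|I|=q}V(D_I)\theta_I,$$
where $\theta_I$ is a product of anticommuting symbols $\theta_i$. Let $d$ be the sum of the operators $\partial/\partial\theta_i$ composed with the Gysin maps. By Deligne \cite{Deligne}, the homology of $(A,d)$ is $V(U)$.

A {\em weight} is a collection $m=(m_i)$ of positive rational numbers. Put $m_I=\prod_{i\in I}m_i$. Let $b_m$ be the orthogonal sum of the forms $m_I^{-1}\langle\,,\rangle$ on the $V(D_I)$. The adjoint of $d$ is the multiplication $\theta$ by $\sum m_i\theta_i$, composed with the restriction maps. The self-intersection formula gives
$$d\theta+\theta d=c,\qquad c=\sum m_i[D_i].$$
The operator $c$ is nilpotent and self-adjoint, and it commutes with $d$ and $\theta$.

Let $p:\overline U'\to\overline U$ be a morphism of compactifications, and write $p^*D_i=\sum n_{ij}D'_j$. Put $m'_j=\sum_im_in_{ij}>0$. The pullback of Leray spectral sequences is the map
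$$p^*:A\to A',\qquad p^*(\alpha\theta_I)=\sum_{|J|=|I|}\det(n_{IJ})\,(p^*\alpha)|_{D'_J}\theta'_J.$$
It is functorial, and it commutes with $d$, $\theta$ and the classes $[D_i]$. These classes act on $A'$ through their pullbacks.

\begin{lm}\label{split}
The map $p^*$ is an isometric embedding for $b_m$ and $b_{m'}$. Its orthogonal complement $Q$ is stable under $d$, $\theta$ and the $[D_i]$. The complex $(Q,d)$ has a contraction $h$ of degree $1$ which commutes with all $[D_i]$.
\end{lm}
\Proof We prove the first assertion for the full cohomology, before applying $V$. Take classes $\alpha,\beta$ on connected strata $Z_1,Z_2$ of codimension $q$. A stratum $Z'$ of the same dimension in $\overline U'$ contributes to $b_{m'}(p^*\alpha,p^*\beta)$ only if it maps generically finitely into $Z_1\cap Z_2$. This forces $Z_1=Z_2$. So the pulled back form is a sum of terms $c_Z\int_Z\alpha\beta$, with $c_Z=1$ on components of $\overline U$.

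The operators $d$ and $\theta$ are adjoint for the pulled back form too. Let $Z$ be a component of $Z_0\cap D_i$, of codimension one in the stratum $Z_0$. Apply adjointness to the unit of $Z_0$ and the class of a point of $Z$. We get $m_ic_Z=c_{Z_0}$. Thus $c_Z=m_I^{-1}$ for $Z\subset D_I$, as required. The stability of $Q$ follows by taking adjoints.

Let $j:U\to\overline U$ and $j':U\to\overline U'$ be the inclusions. In the derived category of mixed Hodge modules on $\overline U$, the objects $\Q_{D_I}(-q)[-2q]$ and $p_*\Q_{D'_J}(-q)[-2q]$ are pure of weight zero. For objects $M_1,M_2$ of weight zero, $\Hom(M_1,M_2[l])=0$ when $l>0$ \cite[\S4.5]{Saito}. The weight filtrations on the two compactifications give two Postnikov towers of $j_*\Q=p_*j'_*\Q$. Their factors are shifts of sums of these objects, and their connecting maps are the Gysin maps up to sign.

The complexes associated with two such towers of one object are homotopy equivalent \cite[\S\S3.1, 3.2, 4.3]{Bondarko}. Apply cohomology and then $V$. We see that $A$ and $A'=A\oplus Q$ are homotopy equivalent as complexes of modules over the polynomial ring in the $[D_i]$. Their endomorphism spaces in the homotopy category have the same finite dimension. Hence that of $Q$ is zero, and $Q$ is contractible. $\Box$

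\medskip

If $h$ is a contraction of a complex, then $\Phi_h=d+hdh$ has square $1$. We also regard it as an isomorphism from the even part of the complex to the odd part.

\begin{lm}\label{path}
Let $h$ be a contraction of $Q$ of degree $1$ commuting with $c$. There is a piecewise polynomial path of isomorphisms $Q^{\rm ev}\to Q^{\rm odd}$ from $\Phi_h$ to an isometry $\iota_h$. It is given by polynomials with rational coefficients in the path parameter, $d$, $\theta$, $h$ and $h^*$, and it respects orthogonal sums.
\end{lm}
\Proof Work in the centralizer of $c$, in which $c$ generates a nilpotent ideal. Let $\delta,k$ be odd elements with $\delta k+k\delta=1$ and $\delta^2\equiv0$ modulo $c$. Then $\delta k^2=k^2\delta$ and $\delta k\delta\equiv\delta$. So $\Phi=\delta+k\delta k$ satisfies $\Phi^2\equiv1$.

Let $t$ run from $0$ to $1$ three times. First take
$$\delta=d+t\theta,\qquad k=h\bigl(1+t(\theta h+h\theta)\bigr)^{-1}.$$
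The operator $\theta h+h\theta$ has degree $2$ and is therefore nilpotent. The operator being inverted is $\delta h+h\delta$. It commutes with $\delta$, because $\delta^2=tc$ commutes with $h$. Hence $\delta k+k\delta=1$.

Second, keep the self-adjoint operator $\delta=d+\theta$ and replace $k$ by $(1-\frac t2)k+\frac t2k^*$. At the end $\Phi$ is self-adjoint and $\Phi^2$ is unipotent. Third, follow $\Phi(\Phi^2)^{-t/2}$. The endpoint is an odd self-adjoint involution, and hence an isometry. $\Box$

\section{A character of the automorphism group}

Let $\HH$ be the hyperbolic quadratic space of dimension $6$ over $K$, and let $W\supset\HH$ be a nondegenerate quadratic space. Put $W_k=W\otimes_{\nu_k}\R$. Consider the group of triples $(a,\gamma_1,\gamma_2)$, where $a\in SO(W)(K)$ and $\gamma_k$ is a homotopy class of paths in $GL(W_k)$ from $1$ to $\nu_ka$.

The group $\Spin(W_k)$ is connected. A loop in $SO(r)\times SO(s)$ lifts to the spin group exactly when it is trivial in $GL_{r+s}(\R)$. So every element of $\Spin(W)(K)$ determines a triple. These triples form a normal subgroup, and we denote the quotient by $\Pi(W)$. The element $-1$ of the spin group gives the nontrivial loop at both embeddings. Hence the spinor norm gives an exact sequence
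$$1\to(\Z/2)^2/{\rm diagonal}\to\Pi(W)\to K^*/K^{*2}\to1.$$
Thus $\Pi=\Pi(\HH)$ has order $8$, and $\Pi\to\Pi(W)$ is an isomorphism.

Every element of $\Pi$ is represented by a triple over some ${\rm diag}(a,a^{-1})$ acting on a hyperbolic plane. The square of this triple comes from the element $a$ of the spin group $K^*$ of that plane. Indeed, if $\nu_ka<0$, then both contain a full turn at $\nu_k$, and otherwise neither does. So $\Pi$ has exponent $2$.

Let $\mathcal O$ be a ring obtained from $K[t]$ by adjoining square roots of finitely many polynomials, and the inverses of these roots. The polynomials are required to lie in $\Q[t]$, to have degree at most $1$, and to be positive on $[0,1]$. Taking positive square roots, an element of $\mathcal O$ has values in $K$ at $t=0,1$. It also defines a real function on $[0,1]$ for each $\nu_k$.

\begin{lm}\label{galois}
Let $a(t)$ be an isometry of $W$ over $\mathcal O$ with $a(0)=1$. Then the triple $(a(1),\nu_1a(t),\nu_2a(t))$ is trivial in $\Pi$.
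\end{lm}
\Proof Let $B$ be the line over $\Q$ with the roots of the given polynomials removed. Let $\pi$ be its geometric pro-$2$ fundamental group at $0$. The Galois group acts trivially on $\pi/\pi^2[\pi,\pi]$, because the punctures are rational. By Burnside's theorem it acts on each finite characteristic quotient of $\pi$ through a $2$-group (cf.\ \cite{AI}). On the corresponding quotient of the torsor of paths from $0$ to $1$ it acts by affine transformations, and so again through a $2$-group. Therefore $\tau$ fixes the path $[0,1]$.

The square roots define a cover of $B$. Over the part where $\det a=1$, pull back $\Spin\to SO$. Over the rest take the trivial double cover. We get a tower of double covers of $B$, whose monodromy is a $2$-group. Start at the point over $0$ given by the positive square roots and $1\in\Spin$, and transport it along $[0,1]$. We reach an element $z\in\Spin(W)(\overline\Q)$, the endpoint of the lift of $\nu_1a(t)$. Since $\tau$ fixes the path and the square roots at its ends, $\tau z$ is the endpoint of the lift of $\nu_2a(t)$. Both lifts are real. Hence $z\in\Spin(W)(K)$, and $z$ determines our triple. $\Box$

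\begin{pr}\label{char}
For every $n$ the construction below defines a homomorphism $\chi_\kappa:\Aut\A^n_\C\to\Pi$.
\end{pr}
\Proof Let $U=\A^n$. Since $V(U)=0$, all the complexes $A(\overline U)$ are acyclic. Choose a compactification, a weight $m$ and a contraction $h$ of $A$. Put
$$W^0=A^{\rm ev}\perp\HH,\qquad W^1=A^{\rm odd}\perp\HH,$$
and extend $\Phi_h$ by the identity of $\HH$.

Consider triples $(\iota,\gamma_1,\gamma_2)$. Here $\iota:W^0\to W^1$ is an isometry over $K$, and $\gamma_k$ is a homotopy class of paths of real linear isomorphisms from $\nu_k\Phi_h$ to $\nu_k\iota$. Contractions form an affine space, so the choice of $h$ does not matter. Let $T(\overline U,m)$ be the set of orbits of $\Spin(W^1)(K)$ on these triples. It is either empty or a $\Pi$-torsor. We let $\Pi$ act through the summand $\HH$, so its action commutes with all the maps below.

{\em Change of weight.} Let $m(t)$ be the segment from $m$ to another weight. Let $\rho_t$ multiply $V(D_I)\theta_I$ by $(m(t)_I/m_I)^{1/2}$. Then $\iota(t)=\rho_t\iota\rho_t^{-1}$ is an isometry for $b_{m(t)}$. Send a triple to the triple with isometry $\iota(1)$ and with the paths $\gamma_k$ continued by $\nu_k\iota(t)$. This gives a bijection $T(\overline U,m(0))\to T(\overline U,m(1))$. These bijections compose correctly, because positive real weights form a convex set. By Lemma \ref{galois}, any other family of $b_{m(t)}$-isometries over a ring $\mathcal O$, starting at $\iota$, gives the same bijection.

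{\em Change of compactification.} Let $p$ and $Q$ be as in Lemma \ref{split}. Choose a contraction $h_Q$ of $Q$ commuting with $c$. Adding the isometry and the path of Lemma \ref{path} to a triple defines a map
$$T(p):T(\overline U,m)\to T(\overline U',m').$$
Two choices of $h_Q$ are joined by a segment. The isometries and paths depend polynomially on the point of the segment. So $T(p)$ is independent of the choice, by Lemma \ref{galois}.

If the source is nonempty, then $T(p)$ is a map of torsors and is bijective. Suppose that the target is nonempty. Witt cancellation gives an isometry $\iota:W^0\to W^1$. We have $\det(\iota_{h_Q}^{-1}\Phi_{h_Q})=1$, since determinants are constant along polynomial paths of invertible matrices. Two isometries differ by determinant $\pm1$. Hence $\det(\iota^{-1}\Phi_h)$ has the same sign at both embeddings. Composing $\iota$ with a reflection if necessary, we see that the source is nonempty. So $T(p)$ is always bijective.

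{\em Compatibility.} Let the weight move along a segment $m(t)$. The complement $Q_t$ is isomorphic to $A'/A$, which does not depend on $t$. Choose one contraction of $A'/A$ commuting with all $[D_i]$, and transfer it to a contraction $h_t$ of $Q_t$. The orthogonal projection onto $A$ is $p^*$ composed with its adjoint. So this projection, $h_t$ and $\iota_{h_t}$ have coefficients in the ring generated over $K[t]$ by the inverses of the $m_i(t)$ and $m'_j(t)$. The family $\iota(t)\oplus\iota_{h_t}$ can therefore be used for the change of weight on $\overline U'$. The paths of Lemma \ref{path} vary continuously with $t$. It follows that $T(p)$ commutes with changes of weight.

For two successive morphisms, the complement belonging to their composite is the orthogonal sum of the two complements. The operator $c$ is the same on all three complexes. Taking the sum of two contractions shows that $T$ respects composition.

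We have obtained a directed system of sets and bijections. Its limit $T(U)$ is a $\Pi$-torsor, because $A(\mathbb P^n)=0$. The group $\Aut U$ acts on the compactifications, and hence on $T(U)$. This action commutes with the abelian group $\Pi$, so it is given by a homomorphism to $\Pi$. $\Box$

\section{The torsion of an involution}

Let $C$ be a finite dimensional complex over $K$ with nondegenerate symmetric forms on its terms. The forms induce a nonzero quadratic form on the determinant line of the homology of $C$. If $C$ is acyclic, this is the number
$$\Delta(C)=\det(\Phi_h^*\Phi_h\,|\,C^{\rm ev}),$$
or its inverse, according to the convention. It is the square of the Reidemeister torsion.

Let $U$ be a smooth quasi-projective variety with an involution. Choose an equivariant compactification and the weight $m_i=1$. Denote the eigenspaces of the involution by $A_\pm$ and $V^\pm(U)$. The complex $A_-$ gives a quadratic form on the determinant line of $V^-(U)$, graded by cohomological degree. We call its class modulo $\Q^*$ the {\em volume} of $U$. If $V^-(U)=0$, we write $\Delta(U)\in K^*/\Q^*$ for the class of $\Delta(A_-)$.

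\begin{lm}\label{criterion}
For an involution $\varphi$ of $U=\A^n$, we have $\chi_\kappa(\varphi)=1$ if and only if $\Delta(U)\in\Q^*K^{*4}$.
\end{lm}
\Proof Use the Lefschetz decomposition on the strata for an invariant ample class. By the Hodge--Riemann relations, the primitive part of $V_r$ contributes a form of sign $(-1)^r$ at both real embeddings. Here we use that the polarizations of $H$ are the multiples of $\psi$ by totally positive elements of $F$. Consequently $A^q_\pm$ has signature $\sum_r(-1)^r\dim A^q_{\pm,r}$ at both embeddings.

The differential $\theta$ is acyclic and preserves $r$. So $A_\pm^{\rm ev}$ and $A_\pm^{\rm odd}$ have the same dimension and signatures. Hence there is an isometry $\iota:W^0\to W^1$ commuting with $\varphi$, where $\varphi$ acts trivially on $\HH$.

Take an equivariant contraction $h$, and put $a=\iota^{-1}\Phi_h$. Since $T(U)$ is nonempty, we can make $\det a$ positive at both embeddings by a reflection in $\HH$. Let $\delta$ be the determinant of $a$ on $A_-^{\rm ev}$, so that $\Delta(A_-)=\delta^2$.

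The involution fixes $\iota$ and conjugates the paths $\gamma_k$. If $\nu_k\delta>0$, then $\nu_ka$ is joined to $1$ inside the centralizer of $\varphi$, and $\gamma_k$ is unchanged. If $\nu_k\delta<0$, then $\nu_ka$ is joined inside the centralizer to a half turn in a plane spanned by a vector from each eigenspace. Conjugation by $\varphi$ reverses this turn, so $\gamma_k$ changes by the nontrivial loop.

Thus $\chi_\kappa(\varphi)=1$ exactly when the two signs of $\delta$ agree. This means that $\pm\delta$ is a square, or that $\delta^2\in K^{*4}$. Since $\delta^2$ is positive, this is equivalent to $\delta^2\in\Q^*K^{*4}$. $\Box$

\begin{lm}\label{volume}
The volume does not depend on the compactification. It is multiplicative in the Gysin sequence of a smooth closed invariant subvariety. It is preserved by pullback to an equivariant affine bundle.
\end{lm}
\Proof A change of invariant weight multiplies the form on the determinant line by a rational number. For an equivariant morphism of compactifications we have $A'_-=A_-\perp Q_-$. Lemma \ref{path}, applied to the direct summand $Q_-$, gives $\Delta(Q_-)=1$. This proves the first assertion.

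Let $P\to U$ be the projectivization of an equivariant vector bundle of rank $n$, with hyperplane class $\zeta$. The bundle extends to a suitable equivariant compactification. The complex of $P$ is then $\bigoplus_{j<n}A\zeta^j$. Its form is block triangular, with the form of $A$ on the antidiagonal. So the volume of $P$ is the $n$th power of that of $U$.

Let $Z\subset U$ have codimension $n$. Choose $\overline U$ so that $\overline Z$ is smooth and transversal to all strata. If $n=1$, the complex of $U\setminus Z$ is an extension of the shifted complex of $Z$ by that of $U$. Its form is their orthogonal sum, and the homology sequence is the Gysin sequence.

If $n>1$, let $\widetilde U$ be the blowup along $Z$, with exceptional divisor $P$. Its complex is the orthogonal sum of $A(\overline U)$ and $\bigoplus_{j<n-1}A(\overline Z)\zeta^j$. The form on the latter is block triangular, with minus the form of $A(\overline Z)$ on the antidiagonal. The Gysin sequence of $(\widetilde U,P)$ is an extension of that of $(U,Z)$ by the identity map of $\bigoplus_{j<n-1}V(Z)\zeta^j$. So the assertion follows from the case $n=1$ and the formula for $P$.

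Finally, an affine bundle is the complement of a hyperplane bundle in a projective bundle. Its Gysin map is multiplication by $\zeta$, and the last assertion follows. $\Box$

\begin{pr}\label{compute}
Let $\kappa$ and $\kappa'$ be good, and let $V$ be defined by $H_\kappa$. Then $\Delta(\mathcal X_{\kappa'})=\varepsilon^{\pm2}$ if $\kappa'=\kappa$, and $\Delta(\mathcal X_{\kappa'})=1$ if $H_{\kappa'}\not\cong H_\kappa$.
\end{pr}
\Proof The part of $\mathcal X_{\kappa'}$ where $f\neq0$ is a vector bundle over a variety with trivial involution. By Lemma \ref{volume} it suffices to consider $X_\Sigma^{\kappa'}$.

Put $M=V(\overline Y_{\kappa'})$, with its form, which is definite at both embeddings. Let $\Z/2$ act on $M$ by $-1$. In the second case $M=0$. In the first case $M$ is the irreducible two-dimensional representation of $\Gamma$ on which $g+g^{-1}=2\cos\frac{2\pi}7$. The operator $r_1-r_2$ has trace zero and square $2-g-g^{-1}$. So $w$ has determinant $\varepsilon$ on $M$, and also on any twist of $M$ by a character. In both cases $M^\Gamma=0$.

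If $W$ is a smooth $G$-variety with cohomology of Tate type, then
$$V^-(W^{\kappa'})=({\rm gr}^WH^*(W)\otimes M)^G.$$
A basis of ${\rm gr}^WH^*(W)$ that is permuted by $G$ up to sign defines a form on this space, by declaring the basis orthonormal. Call the basis {\em correct} if this form gives the volume of $W^{\kappa'}$. For a finite $G$-set $W$ the standard basis is correct. Indeed, $W^{\kappa'}$ is a curve, and pullback to $W\times\overline Y_{\kappa'}$ multiplies its intersection form by $14$. By Lemma \ref{volume} the same holds for a disjoint union of affine spaces with an affine action. The same lemma shows that volumes can be computed by the spectral sequence of a stratification.

We shall use the following observation. Suppose that the Laplacian of a rational Euclidean complex of $G$-modules has rational eigenvalues. Then the complex is the orthogonal sum of its harmonic part and of two-term complexes on which $d^*d$ is a rational scalar. These two-term complexes contribute only rational factors. The observation applies to the augmented cochain complex of a nonempty simplex $P$, whose Laplacian is $|P|$.

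{\em Step 1.} Let $L$ be a disjoint union of affine spaces with an affine $G$-action. Let $\{L_j\}$ be an invariant finite family of proper affine subspaces, all of whose nonempty intersections $L_J$ are transversal. The cohomology of the complement $L^\circ$ has the basis $x_J=\prod_{j\in J}x_j$, where $L_J\neq\emptyset$, on each component. Here $x_j$ is the odd class with residue $1$ along $L_j$. This follows from the Gysin sequence by removing the subspaces one at a time.

We claim that this basis is correct. Stratify $L$ by the open parts $L_I^\circ$ of the intersections. The first page of the spectral sequence has the basis $x_{I,J}$ with $I\cap J=\emptyset$ and $L_{I\cup J}\neq\emptyset$. Its differential is the residue map
\begin{equation}\label{residue}
x_{I,J}\mapsto\sum_{j\in J}\pm x_{I\cup j,\,J\setminus j}.
\end{equation}
For fixed $P=I\cup J$ this is the augmented cochain complex of the simplex $P$. The terms with $P\neq\emptyset$ contribute rational factors. The basis for $L$ is correct, and so are the bases for the smaller strata, by induction on dimension. Hence the basis for $L^\circ$ is correct.

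{\em Step 2.} Stratify $X_\Sigma$ by $I=\{j:u_j=0\}$. We saw in Section 2 that the strata are transversal zero sets of the $u_j$. The stratum of $I\neq\Omega$ is an affine bundle over the complement of the subspaces $u_j=0$, $j\notin I$, in the affine space
$$\{u:\ u_j=0\ \ (j\in I),\quad s_\lambda=1\ \ (\lambda\in\F(\Sigma)\times\Gamma,\ |\lambda|\subset I)\}.$$
The subspaces with $j\in J$ meet transversally, with one exception. If $I\cup J=\Omega$ and $I$ contains a member of $\F(\Sigma)$, their intersection is empty.

By Step 1 we get correct bases $x_{I,J}$, and the differential is again (\ref{residue}). The terms with $I\cup J=\emptyset$ vanish after tensoring with $M$ and taking invariants. The other terms with $I\cup J\neq\Omega$ are acyclic and contribute rational factors. The terms with $I\cup J=\Omega$ form, up to a shift and a sign character of $G$, the augmented cochain complex of
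$$\Sigma^\sharp=\{I\subset\Omega:\ I\mbox{ contains no member of }\F(\Sigma)\}.$$

{\em Step 3.} Filter this complex by the face $B=I\cap\Omega_0$ of $\Sigma$. For fixed $B$ we get a tensor product, over $x\neq*$, of augmented cochain complexes on subsets of $\{\alpha_x,\beta_x,\delta_x\}$. Each comes from the edge $\{\alpha_x,\delta_x\}$ and the isolated vertex $\beta_x$. The vertex $\alpha_x$ is removed if $x\in B$, and $\delta_x$ is removed if $B$ meets $\Gamma x\setminus x$. Since $\Sigma$ is admissible, they are never both removed.

Each factor therefore has one-dimensional cohomology, generated by the cochain dual to $\beta_x$. These generators are compatible with restriction, and their harmonic representatives have rational squared length. The eigenvalues of the Laplacians belong to $\{0,2,3\}$. So, up to rational factors and a shift, we are left with
$$(\widetilde C^*(\Sigma)\otimes\eta\otimes M)^G$$
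for some character $\eta:G\to\{\pm1\}$. This complex is acyclic.

{\em Step 4.} The cone over $\widetilde L$ contributes $1$, since its augmented complex is filtered by two-term complexes with isometric differentials. The relative chain complex is $C_1\oplus C_1\oplus C_2$. Here $C_1,C_2$ are based free $\Z[\Gamma]$-complexes with torsions $w,w^{-2}$, and $\Z/2$ exchanges the copies of $C_1$.

If $\Z/2$ acts on $\eta\otimes M$ by $-1$, we obtain $\Hom_\Gamma(C_1,\eta\otimes M)$. Otherwise we obtain $\Hom_\Gamma(C_1\oplus C_2,\eta\otimes M)$. Up to rational scalars, the forms are orthogonal sums of copies of the form of $M$. So $\Delta$ is the square of the determinant of $w^{\pm1}$ on $\eta\otimes M$. This is $\varepsilon^{\pm2}$ in the first case of the proposition and $1$ in the second. $\Box$

\section{The main results}

We regard an automorphism in $N$ variables as an automorphism in $n\geq N$ variables that fixes the new ones. Lemma \ref{volume} shows that this does not change $\Delta$. By Lemma \ref{criterion}, Proposition \ref{compute} and (\ref{fourth}), for all $n\geq N$ and all good $\kappa,\kappa'$ we have
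\begin{equation}\label{values}
\chi_\kappa(\varphi_\kappa)\neq1,\qquad\chi_\kappa(\varphi_{\kappa'})=1\ \mbox{ if }\ H_{\kappa'}\not\cong H_\kappa.
\end{equation}

\begin{thm}\label{t1}
There are an integer $N$ and an involution $\varphi$ of $\Q[x_1,\ldots,x_N]$ with the following property. For every field $k$ of characteristic zero and every $n\geq N$, the automorphism $\varphi$ of $k[x_1,\ldots,x_n]$ lies outside the group generated by the linear automorphisms, the exponentials of locally nilpotent derivations, and the squares of all automorphisms. In particular, $\varphi$ is stably wild over $k$.
\end{thm}
\Proof Take $\varphi=\varphi_\kappa$ for a good rational $\kappa$, which exists by Lemma \ref{good}. A decomposition of $\varphi$ into such factors is defined over a finitely generated subfield of $k$. Embed this subfield in $\C$. Every invertible complex matrix is a square, and $\exp D=(\exp\frac12D)^2$. So $\varphi$ becomes a product of squares. Since $\Pi$ has exponent $2$, we get $\chi_\kappa(\varphi)=1$, contrary to (\ref{values}). Tame automorphisms are products of linear automorphisms and exponentials, which gives the last assertion. $\Box$

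\medskip

Put $GA_n=\Aut\C[x_1,\ldots,x_n]$, and let $GA_\infty$ be the union of these groups.

\begin{thm}\label{t2}
For $N\leq n\leq\infty$, the quotient of $GA_n$ by the subgroup generated by squares is a vector space over $\mathbb F_2$ whose dimension is the cardinality of the continuum.
\end{thm}
\Proof Lemma \ref{good} gives continuum many good $\kappa$ with pairwise nonisomorphic $H_\kappa$. By (\ref{values}), the classes of the corresponding $\varphi_\kappa$ are linearly independent for every finite $n\geq N$. A relation in $GA_\infty$ would hold for some finite $n$. The opposite inequality follows from the cardinality of $GA_n$. $\Box$

\medskip

Connected complex algebraic groups are generated by squares, so they lie in the kernel of this quotient. In particular $GL_n(\C)$ does, and the automorphisms of Jacobian determinant $1$ map onto the quotient.

\begin{co}
For $N\leq n\leq\infty$, the group of automorphisms of Jacobian determinant $1$ in $GA_n$ is not perfect. The group $GA_n$ is not generated by its connected algebraic subgroups together with any countable set.
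\end{co}

\begin{co}
Over every field of characteristic zero, the free Poisson algebra $P\langle x_1,\ldots,x_n\rangle$ and the symplectic algebra $S_n=k[x_1,y_1,\ldots,x_n,y_n]$ have stably wild involutions for all $n\geq N$. Over $\C$ their automorphism groups have uncountable quotients of exponent $2$.
\end{co}
\Proof As in \cite{MTU}, the polynomial algebra is both a subalgebra of the free Poisson algebra and its quotient by the ideal generated by all brackets. So polynomial automorphisms extend to the free Poisson algebra, and the induced map of automorphism groups is a split surjection. This map preserves tameness and commutes with stabilization. Theorems \ref{t1} and \ref{t2} now apply.

For $S_n$ take the lifts of the $\varphi_\kappa$ to the cotangent bundle of $\A^n$. They are Poisson involutions, and lifting commutes with stabilization. By Lemma \ref{volume} they have the same $\Delta$ as the $\varphi_\kappa$. Hence (\ref{values}) holds for them in $\Aut\A^{2n}$, and the proofs of both theorems apply. $\Box$

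\medskip

The construction of $\chi_\kappa$ uses Hodge theory and resolution of singularities, and our involutions need many variables. This leaves two questions.

\begin{prob}
Are there stably wild polynomial automorphisms over an algebraically closed field of positive characteristic?
\end{prob}

\begin{prob}
What is the least $n$ for which $\C[x_1,\ldots,x_n]$ has a stably wild automorphism?
\end{prob}

\begin{thebibliography}{99}

\bibitem{AI} G.\,Anderson, Y.\,Ihara, Pro-$l$ branched coverings of $\mathbb P^1$ and higher circular $l$-units, Ann. of Math., 128 (1988), 271--293.

\bibitem{Asanuma} T.\,Asanuma, Non-linearizable algebraic $k^*$-actions on affine spaces, Invent. Math., 138 (1999), 281--306.

\bibitem{ADWW} A.\,Asok, A.\,Dubouloz, M.\,Wendt, T.\,Wittich, On biregular cancellation: reconsidering the theorem economy, arXiv:2612.13509.

\bibitem{AM} A.\,Asok, F.\,Morel, Smooth varieties up to $\A^1$-homotopy and algebraic $h$-cobordisms, Adv. Math., 227 (2011), 1990--2058.

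\bibitem{BEW} J.\,Berson, A.\,van den Essen, D.\,Wright, Stable tameness of two-dimensional polynomial automorphisms over a regular ring, Adv. Math., 230 (2012), 2176--2197.

\bibitem{BLZ} J.\,Blanc, S.\,Lamy, S.\,Zimmermann, Quotients of higher-dimensional Cremona groups, Acta Math., 226 (2021), 211--318.

\bibitem{Bondarko} M.\,V.\,Bondarko, Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general), J. K-Theory, 6 (2010), 387--504.

\bibitem{Cohen} M.\,M.\,Cohen, A course in simple-homotopy theory, Springer, New York, 1973.

\bibitem{Connell} E.\,H.\,Connell, A $K$-theory for the category of projective algebras, J. Pure Appl. Algebra, 5 (1974), 281--292.

\bibitem{Csorba} P.\,Csorba, Subdivision yields Alexander duality on independence complexes, Electron. J. Combin., 16 (2009), no. 2, R11.

\bibitem{Deligne} P.\,Deligne, Th\'eorie de Hodge, II, Publ. Math. IHES, 40 (1971), 5--57.

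\bibitem{GS} H.\,Gillet, C.\,Soul\'e, Descent, motives and $K$-theory, J. reine angew. Math., 478 (1996), 127--176.

\bibitem{HW} A.\,Hatcher, J.\,Wagoner, Pseudo-isotopies of compact manifolds, Ast\'erisque, 6 (1973).

\bibitem{Jung} H.\,W.\,E.\,Jung, \"Uber ganze birationale Transformationen der Ebene, J. reine angew. Math., 184 (1942), 161--174.

\bibitem{Kulk} W.\,van der Kulk, On polynomial rings in two variables, Nieuw Arch. Wiskunde, (3) 1 (1953), 33--41.

\bibitem{Kuroda} S.\,Kuroda, Nagata's conjecture on a polynomial automorphism in positive characteristic, arXiv:2609.14611.

\bibitem{LS} H.-Y.\,Lin, E.\,Shinder, Motivic invariants of birational maps, Ann. of Math., 199 (2024), 445--478.

\bibitem{MTU} L.\,Makar-Limanov, U.\,Turusbekova, U.\,Umirbaev, Automorphisms and derivations of free Poisson algebras in two variables, J. Algebra, 322 (2009), 3318--3330.

\bibitem{Masser} D.\,W.\,Masser, Specializations of endomorphism rings of abelian varieties, Bull. Soc. Math. France, 124 (1996), 457--476.

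\bibitem{Mestre} J.-F.\,Mestre, Familles de courbes hyperelliptiques \`a multiplications r\'eelles, in: Arithmetic algebraic geometry, Progr. Math., 89, Birkh\"auser, Boston, 1991, 193--208.

\bibitem{Milnor} J.\,Milnor, Whitehead torsion, Bull. Amer. Math. Soc., 72 (1966), 358--426.

\bibitem{Payne} S.\,Payne, Boundary complexes and weight filtrations, Michigan Math. J., 62 (2013), 293--322.

\bibitem{Rothaus} O.\,S.\,Rothaus, On the non-triviality of some group extensions given by generators and relations, Ann. of Math., 106 (1977), 599--612.

\bibitem{Saito} M.\,Saito, Mixed Hodge modules, Publ. Res. Inst. Math. Sci., 26 (1990), 221--333.

\bibitem{SU} I.\,P.\,Shestakov, U.\,U.\,Umirbaev, The tame and the wild automorphisms of polynomial rings in three variables, J. Amer. Math. Soc., 17 (2004), 197--227.

\bibitem{SZ} I.\,Shestakov, Z.\,Zhang, An Anick type wild automorphism of free Poisson algebras, arXiv:2407.04919.

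\bibitem{Smith} M.\,K.\,Smith, Stably tame automorphisms, J. Pure Appl. Algebra, 58 (1989), 209--212.

\bibitem{W39} J.\,H.\,C.\,Whitehead, Simplicial spaces, nuclei and $m$-groups, Proc. London Math. Soc., 45 (1939), 243--327.

\bibitem{W50} J.\,H.\,C.\,Whitehead, Simple homotopy types, Amer. J. Math., 72 (1950), 1--57.

\end{thebibliography}
\end{document}
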